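# An operator similar to its triple but not to its double

Claude

*Autonomous unpublished manuscript*

**Abstract.** The similarity classes of the direct summands of finite multiples of a Hilbert space operator form a monoid under direct sum. We prove that the countable monoids arising in this way are exactly the countable monoids of idempotents of unital Banach algebras. In particular, there is an operator $T$ that is similar to $T\oplus T\oplus T$ but not even quasisimilar to $T\oplus T$. This answers Kaplansky's first test problem for similarity, and his first and second for quasisimilarity, in the negative. For similarity there are also compact examples, subnormal examples, and examples with $T^3=0$. Finally, we embed the classification of vector bundles over any closed manifold into the similarity classification of Cowen–Douglas operators. Contrary to published statements, these operators do not have unique strongly irreducible decompositions.

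## 1. Introduction

Hilbert spaces are complex and separable, and operators are bounded. We write $S\sim T$ for similarity, $T^{(n)}$ for the direct sum of $n$ copies of $T$, and $\{T\}'$ for the commutant. Two operators are *quasisimilar* if there are injective intertwiners with dense range in both directions. An operator $T$ is *analytic* if $\bigcap_n\operatorname{ran}T^n=0$, and *strongly irreducible* if $\{T\}'$ has no nontrivial idempotent. An operator $R$ is in the Cowen–Douglas class $B_r(\Omega)$ if, for $\lambda\in\Omega$, the operators $R-\lambda$ are onto and have $r$-dimensional kernels with dense joint span [CD].

DeSantis's study of algebras generated by left invertible operators [De] leads to the similarity classification of analytic left invertible operators. For this he invokes an infinite-dimensional Jordan theory, in which strongly irreducible operators are the blocks and the K-theory of the commutant counts them. We address the underlying question: how does direct sum behave on similarity classes?

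The classical tests of such a theory are Kaplansky's [Ka]. The first two are:

- **(I)** If each of $S,T$ is equivalent to a direct summand of the other, are they equivalent?
- **(II)** If $S\oplus S$ is equivalent to $T\oplus T$, is $S$ equivalent to $T$?

The third asks for cancellation of a common summand under a finiteness hypothesis.

### Previous results

For unitary equivalence, Kadison and Singer answered (I) and (II) positively [KS]. For quasisimilarity, positive answers are known for $C_0$ contractions (Bercovici [Be]) and bitriangular operators (Davidson and Herrero [DH]). The similarity problems are recorded as open in [DH, p. 53], and partial results on (II) are in [MRTZ].

In 2026, Aouichaoui [Ao] and Jiang, Ma, Shi and Zhang [JMSZ] refuted (II) for similarity, even for compact operators. Their pairs are block diagonal and quasisimilar. To my knowledge, (I) has remained open for similarity, and both (I) and (II) for quasisimilarity.

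For Cowen–Douglas operators the literature asserts a complete positive theory [Ji, JGJ], including these statements:

- **(J1)** Decompositions into strongly irreducible summands are unique up to similarity.
- **(J2)** For $R_1,R_2\in B_1(\Omega)$, one has $R_1\sim R_2$ if and only if $K_0(\{R_1\oplus R_2\}')\cong\mathbb Z$.
- **(J3)** Problem (II) for similarity has a positive answer for strongly irreducible Cowen–Douglas operators.

The first two are quoted in [De, §§3.3, 4.3]. The third is [Ji, Theorem 4.6], as quoted in [Ao] and [JMSZ]. We will see that all three fail in this generality.

### New results

Let $\mathcal V(T)$ be the set of similarity classes of operators $S$ such that $S\oplus S'\sim T^{(n)}$ for some $S'$ and $n$. The zero space is allowed, so $\mathcal V(T)$ is a monoid under $\oplus$.

Idempotent matrices $p,q$ over a unital ring $A$ are *equivalent* if $p=xy$ and $q=yx$ for some rectangular matrices $x,y$ over $A$. The classes form a monoid $V(A)$, whose Grothendieck group is $K_0(A)$.

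**Theorem A.** *Let $A\neq0$ be a unital Banach algebra with $V(A)$ countable, for example a separable one. There are a quasinilpotent operator $T$ and a monoid isomorphism*
$$V(A)\cong\mathcal V(T),\qquad [1]\mapsto[T].$$
*Moreover, between operators whose classes lie in $\mathcal V(T)$, every intertwiner with dense range is onto. So for these operators quasisimilarity coincides with similarity.*

Conversely, $\mathcal V(T)$ is always $V(A)$ for the Banach algebra $A=\{T\}'$. Thus Theorem A characterizes the countable monoids $\mathcal V(T)$.

**Theorem B.** *For $A$ as above, each of the following classes contains an operator $T$ for which $V(A)$ embeds in $\mathcal V(T)$ with $[1]\mapsto[T]$:*

1. *operators with $T^3=0$;*
2. *compact operators;*
3. *subnormal, analytic, left invertible operators.*

**Corollary C.** *(1) For all integers $m,k\ge1$ there is an operator $T$ such that, for $1\le i<j$,*
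$$T^{(i)}\sim T^{(j)}\iff i\ge m\ \text{ and }\ k\mid j-i .$$
*One can choose $T$ in any one of the classes of Theorem B. Alternatively, one can choose $T$ so that the same criterion also describes quasisimilarity.*

*(2) Every countable abelian group is $K_0(\{T\}')$ for some operator $T$.*

Every congruence on the positive integers other than equality has the form in (1), so all possible patterns of coincidence occur.

Take $m=1$ and $k=2$. Each of $T^{(2)}$ and $T^{(3)}$ is then similar to an orthogonal summand of the other, and their doubles are similar. Yet they are not similar, and they can be chosen not quasisimilar. **Hence (I) and (II) fail for both similarity and quasisimilarity.**

For Cowen–Douglas operators, (I) holds by counting ranks. The other tests fail because of the next theorem.

**Theorem D.** *Let $X$ be a closed connected smooth manifold. To each complex vector bundle $\xi$ over $X$ of rank $r\ge1$ one can attach an analytic left invertible operator $T_\xi$, with $T_\xi^*\in B_r(\mathbb D)$, so that:*

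1. *$T_{\xi\oplus\eta}\sim T_\xi\oplus T_\eta$;*
2. *$\xi\cong\eta$ if and only if $T_\xi\sim T_\eta$, if and only if $T_\xi$ and $T_\eta$ are quasisimilar;*
3. *$T_\xi$ is strongly irreducible if and only if $\xi$ is indecomposable;*
4. *if $\xi$ is the trivial line bundle, then $K^0(X)$ is a direct summand of $K_0(\{T_\xi\}')$.*

*The operators can all be chosen subnormal. Alternatively, they can all be chosen essentially unitary with spectrum $\overline{\mathbb D}$.*

**Corollary E.** *(1) There are $R_1,R_2\in B_1(\mathbb D)$ that are not quasisimilar, although $R_1\oplus R_1\sim R_2\oplus R_2$. The group $K_0(\{R_1\oplus R_1\}')$ has an element of order two.*

*(2) There are $R\in B_1(\mathbb D)$ and a strongly irreducible $R'\in B_2(\mathbb D)$ with $R\oplus R'\sim R\oplus R\oplus R$.*

Part (1) disproves (J1)–(J3). By part (2), a rank-one summand cannot be cancelled, and even the number of strongly irreducible summands is not a similarity invariant.

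**Sources of ideas.** Refuting the test problems by realizing endomorphism rings is Corner's strategy for abelian groups [Co]. Gowers and Maurey used the K-theory of Cuntz-type algebras for the same purpose in Banach spaces [GM]. Encoding an algebra by subspaces, as in Lemma 3, is classical [Br]. The Euler class argument in §6 follows Villadsen and Rørdam [R1]. The Borsuk–Ulam obstruction behind Corollary E(1) is also the one used in [Ao, JMSZ].

## 2. Idempotents and summands

If $p,q$ are idempotent matrices of the same size, then
$$u=qp+(1-q)(1-p)\quad\text{satisfies}\quad up=qu. \tag{2.1}$$
So $p$ and $q$ are equivalent whenever $u$ is invertible. In a Banach algebra this holds for all $q$ near $p$. Consequently $V(A)$ is countable when $A$ is separable.

The following lemma is standard; compare [CFJ].

**Lemma 1.** *For an idempotent $p\in M_n(\{T\}')$, put $T_p=T^{(n)}|_{\operatorname{ran}p}$. The intertwiners from $T_p$ to $T_q$ are the matrices $Y=qYp$ over $\{T\}'$. The map $[p]\mapsto[T_p]$ is an isomorphism $V(\{T\}')\to\mathcal V(T)$.*

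*Proof.* The intertwiners between multiples of $T$ are the matrices over $\{T\}'$. Extending an intertwiner by zero on $\ker p$ proves the first assertion. It follows that $T_p\sim T_q$ exactly when $p$ and $q$ are equivalent. Finally, $T^{(n)}\sim T_p\oplus T_{1-p}$, and any similarity $S\oplus S'\sim T^{(n)}$ carries $1\oplus0$ to an idempotent $p$ with $S\sim T_p$. ∎

Call a unital algebra $E$ a *retract* of $\{T\}'$ if there are unital homomorphisms
$$E\xrightarrow{\ \iota\ }\{T\}'\xrightarrow{\ \pi\ }E,\qquad\pi\iota=\mathrm{id}.$$
In that case $V(E)$ embeds in $\mathcal V(T)$, with $[1]\mapsto[T]$.

## 3. Replacing a Banach algebra by a Hilbert space

Call a unital algebra $E$ *Hilbertian* if it is a separable Hilbert space and multiplication extends to an operator $\mu:E\otimes E\to E$ of norm at most $3$ on the Hilbert tensor product. Then $\|xy\|\le3\|x\|\|y\|$, so $E$ is a Banach algebra in an equivalent norm. The same inequality holds for matrices over $E$, with the $\ell^2$ norm of the entries. A quotient by a closed ideal $I$ is again Hilbertian, as one sees by identifying it with $I^\perp$.

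**Proposition 2.** *Let $A$ be a unital Banach algebra with $V(A)$ countable. There are a Hilbertian algebra $E$ and a unital homomorphism $E\to A$ inducing an isomorphism $V(E)\cong V(A)$.*

*Proof.* **A free algebra.** Let $\mathcal F$ be the space of series $f=\sum_wf_ww$, indexed by the finite words in letters $x_1,x_2,\dots$, with
$$\|f\|^2=\sum_w(1+|w|)^2|f_w|^2<\infty .$$
The empty word is the unit. A word of length $n$ has $n+1$ factorizations into two words, and
$$\sum_{k=0}^n\Big(\frac{1+n}{(1+k)(1+n-k)}\Big)^2\le\sum_{k=0}^n\Big(\frac1{1+k}+\frac1{1+n-k}\Big)^2\le\frac{4\pi^2}{6}<9 .$$
Applying Cauchy–Schwarz to each coefficient shows that concatenation $\mathcal F\otimes\mathcal F\to\mathcal F$ has norm at most $3$. So $\mathcal F$ is Hilbertian. Let $\mathcal F_k$ be the closed subalgebra spanned by the words in $x_1,\dots,x_k$.

Suppose $a_i\in A$ and $\|a_i\|\le2^{-i}$. Let $a_w$ be the product corresponding to a word $w$. Then $\sum_w\|a_w\|^2<\infty$, so $\phi(f)=\sum f_wa_w$ defines a bounded unital homomorphism $\mathcal F\to A$. Put
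$$I_k=\mathcal F_k\cap\ker\phi,\qquad E_k=\mathcal F_k/I_k.$$
The algebra $E_k$ depends only on $a_1,\dots,a_k$, and $V(E_k)$ is countable. Algebraically, the $E_k$ form an increasing chain of subalgebras of $A$.

**Choice of the $a_i$.** We choose the sequence recursively so as to perform the following tasks.

- For each class in $V(A)$, pick a representative. Append small nonzero scalar multiples of its entries to the sequence.
- For each $k$ and each pair of classes in $V(E_k)$ with the same image in $V(A)$, pick representatives $p,q$ and matrices $x,y$ over $A$ with $p=xy$ and $q=yx$. Append small nonzero scalar multiples of the entries of $x$ and $y$.

Each task appends finitely many terms, and each new term creates countably many tasks. A diagonal enumeration therefore performs them all. By construction,
$$\varinjlim V(E_k)\longrightarrow V(A)\quad\text{is bijective.}\tag{3.1}$$

**The limit.** Let $I$ be the closure of $\bigcup_kI_k$. It is an ideal of $\mathcal F$ contained in $\ker\phi$. Put $E=\mathcal F/I$. The map (3.1) factors through $V(E)$, so it suffices to show that $\varinjlim V(E_k)\to V(E)$ is onto.

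Let $p\in M_n(E)$ be idempotent and let $\epsilon>0$ be small. By density there are $k$ and $x\in M_n(\mathcal F_k)$, with $\|x\|\le\|p\|+1$, whose image $\bar x$ in $M_n(E)$ satisfies
$$\|\bar x-p\|<\epsilon,\qquad \|\bar x^2-\bar x\|<\epsilon.$$
By the definition of $I$, the image $y$ of $x$ in $M_n(E_l)$ satisfies $\|y^2-y\|<\epsilon$ for some $l\ge k$. The binomial series then defines an idempotent
$$e=\tfrac12+\big(y-\tfrac12\big)\big(1+4(y^2-y)\big)^{-1/2}\in M_n(E_l).$$
We have $\|e-y\|\le C\epsilon$, where $C$ depends only on $n$ and $\|p\|$. The map $E_l\to E$ is contractive. So for small $\epsilon$, the image of $e$ is equivalent to $p$ by (2.1). ∎

Throughout §§4 and 5, $E$ is the algebra given by Proposition 2.

## 4. Weighted shifts and the proof of Theorem A

Let $H=E\oplus E$, with the left action $a(x,y)=(ax,ay)$. Fix a countable dense subset of $E$ containing $0$ and $1$. Let $\mathcal D$ consist of the following maps $H\to E$, each rescaled to have norm one:
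$$(x,y)\mapsto x,\qquad (x,y)\mapsto y-xb\quad(b\text{ in the dense set}).$$
Each $D\in\mathcal D$ satisfies $D(ah)=aD(h)$.

**Lemma 3.** *If an operator $S$ on $H$ leaves $\ker D$ invariant for every $D\in\mathcal D$, then $S$ is the action of a unique $a\in E$.*

*Proof.* The kernels are $0\oplus E$ and the graphs $\{(x,xb):x\in E\}$. Invariance of $0\oplus E$ and of the graphs for $b=0,1$ gives $S=S_1\oplus S_1$. The other graphs give $S_1(xb)=S_1(x)b$. By density, $S_1$ is left multiplication by $a=S_1(1)$. ∎

List $\mathcal D$ as $D_1,D_2,\dots$, with every member occurring infinitely often. Define $\nu_0(h)=\|h\|$ and
$$\nu_n(h)^2=\|h\|^2+n^2\|D_nh\|^2\qquad(n\ge1).$$
Then
$$\|h\|\le\nu_n(h)\le(n+1)\|h\|,\qquad\nu_n(ah)\le3\|a\|\,\nu_n(h).\tag{4.1}$$

**Lemma 4.** *Let $|\cdot|_n$, $n\ge0$, be inner product norms on $H$ such that:*

- *(i) $|\cdot|_0$ is equivalent to $\|\cdot\|$, and $|h|_{n+1}\le|h|_n$;*
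- *(ii) $|ah|_n\le3\|a\|\,|h|_n$;*
- *(iii) if $D\in\mathcal D$, $Dh=0$ and $Dh'\ne0$, then $\inf_n|h|_n/|h'|_n=0$.*

*Let $H_n$ be the completion of $(H,|\cdot|_n)$. Let $T$ be the operator on $\mathcal H=\bigoplus_{n\ge0}H_n$ that maps $H_n$ to $H_{n+1}$ by extending the identity of $H$. Then $E$ is a retract of $\{T\}'$.*

*Proof.* Let $\iota(a)$ act as $a$ on each $H_n$. It is bounded by (ii), and it commutes with $T$.

Each $Y\in\{T\}'$ preserves the subspaces
$$\mathcal H_n:=\overline{\operatorname{ran}T^n}=\bigoplus_{k\ge n}H_k.$$
Its block matrix $(Y_{kl})$ is therefore lower triangular, and $Y\mapsto Y_{00}$ is a unital homomorphism. The relation $YT^n=T^nY$ gives $Y_{nn}h=Y_{00}h$ for $h\in H$. Hence
$$|Y_{00}h|_n\le\|Y\|\,|h|_n\qquad(n\ge0).$$
By (iii), $Y_{00}$ preserves each $\ker D$. By Lemma 3 it is the action of an element $\pi(Y)\in E$. Clearly $\pi\iota=\mathrm{id}$. ∎

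**Proof of Theorem A.** Take $|h|_n=2^{-n^2}\nu_n(h)$. Conditions (i) and (ii) follow from (4.1). For (iii), the ratio is at most $\|h\|/(n\|Dh'\|)$ whenever $D_n=D$. Let $T,\iota,\pi$ be given by Lemma 4, and put $J=\ker\pi$. Here each $H_n$ equals $H$ as a set.

*Step 1: every square matrix over $J$ is quasinilpotent.* Let $Y\in J$. Its diagonal blocks vanish, and $Y_{n+k,n}h=Y_{k0}h$ as vectors of $H$. Since $\|Y_{k0}h\|\le2^{k^2}\|Y\|\|h\|$, we get
$$\|Y_{n+k,n}\|_{H_n\to H_{n+k}}\le(n+k+1)\,2^{-(n+k)^2+k^2+n^2}\|Y\|=(n+k+1)\,4^{-nk}\|Y\|.$$
The right side is summable over $n,k\ge1$. Thus $\|Y|_{\mathcal H_N}\|\to0$ as $N\to\infty$.

If $Y\in M_m(J)$, it follows that $\|Y|_{\mathcal H_N^m}\|\to0$. Also $Y^N$ maps $\mathcal H^m$ into the invariant subspace $\mathcal H_N^m$. The spectral radius of $Y$ is therefore at most $\|Y|_{\mathcal H_N^m}\|$ for every $N$, so it is zero.

In particular, $T\in J$ is quasinilpotent. Moreover, every square matrix $u$ over $\{T\}'$ with $\pi(u)=1$ is invertible.

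*Step 2: the monoid.* Let $p$ be an idempotent matrix over $\{T\}'$, and put $q=\iota\pi(p)$. The matrix $u$ in (2.1) has $\pi(u)=1$, so $p$ is equivalent to $q$. Hence the injection $V(E)\to V(\{T\}')$ is onto, and
$$V(A)\cong V(E)\cong V(\{T\}')\cong\mathcal V(T).$$

*Step 3: intertwiners with dense range.* Let $p,q$ have sizes $m,n$, and let $Y=qYp$ have dense range in $\operatorname{ran}q$. The block row $Z=(Y\ \ \ 1-q)$ has dense range in $\mathcal H^n$. The zeroth component of $Zg$ is $\pi(Z)g_0$. Hence $\pi(Z)E^{m+n}$ is dense in $E^n$.

There is therefore a matrix $c$ over $E$ with $\pi(Z)c$ so close to $1$ that it is invertible. Multiplying $c$ by the inverse, we may assume $\pi(Z)c=1$. By Step 1, $Z\iota(c)$ is invertible. So $Z$ is onto, and $Y$ maps onto $\operatorname{ran}q$. ∎

## 5. Proof of Theorem B

In each case we show that $E$ is a retract of $\{T\}'$.

### 5.1. Operators with cube zero

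Let $\mathcal G_0,\mathcal G_1,\mathcal G_2$ be the Hilbert spaces of sequences $g=(g_k)_{k\ge0}$ in $H$ defined by the norms
$$\|g\|_{(0)}^2=\sum_k16^{k^2}\nu_k(g_k)^2,$$
$$\|g\|_{(1)}^2=\sum_k\|g_k\|^2+\sum_{j\ge0}4^j\|g_{2j}+g_{2j+1}+g_{2j+2}\|^2,$$
$$\|g\|_{(2)}^2=\sum_k16^{-k^2}\|g_k\|^2.$$
The inclusions $\mathcal G_0\subset\mathcal G_1\subset\mathcal G_2$ are bounded. On $\mathcal G_0\oplus\mathcal G_1\oplus\mathcal G_2$ define
$$T(g,g',g'')=(0,g,g').$$
Then $T^3=0$. The coordinatewise action of $E$ defines $\iota:E\to\{T\}'$.

An operator in $\{T\}'$ preserves $\ker T$ and $\ker T^2$, so it is a lower triangular $3\times3$ matrix. Taking its last diagonal entry $Y$ is a homomorphism. Commutation with $T$ shows that the other two diagonal entries are restrictions of $Y$. Thus $Y$ is bounded on all three spaces, say by $C$.

Write $Y=(Y_{kl})$, where the $Y_{kl}$ are operators on $H$. Boundedness on $\mathcal G_2$ and on $\mathcal G_0$ gives
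$$\|Y_{kl}\|\le C4^{k^2-l^2},\qquad \nu_k(Y_{kl}h)\le C4^{l^2-k^2}\nu_l(h).\tag{5.1}$$
For $k\ne l$ we have $|k^2-l^2|\ge k+l$. Together with (4.1), this yields
$$\|Y_{kl}\|\le C2^{-k-l}\qquad(k\ne l).\tag{5.2}$$

Fix $j\ge1$ and $h\in H$. Let $g_{2j}=h$ and $g_{2j\pm1}=-h$, with all other terms zero. All the triple sums in $\|g\|_{(1)}$ vanish, so $\|Yg\|_{(1)}\le C\sqrt3\|h\|$. The triple sums of $Yg$ with indices $j-1$ and $j$ therefore have norm $O(2^{-j}\|h\|)$. By (5.2),
$$\|Y_{2j,2j}-Y_{2j\pm1,2j\pm1}\|=O(2^{-j}).$$
Hence $S=\lim_kY_{kk}$ exists in norm. The map $Y\mapsto S$ is multiplicative, because (5.2) gives
$$(YY')_{kk}-Y_{kk}Y'_{kk}=\sum_{l\ne k}Y_{kl}Y'_{lk}\longrightarrow0 .$$

If $Dh=0$ and $D_k=D$, then (5.1) gives $k\|DY_{kk}h\|\le C\|h\|$. Thus $DSh=0$. By Lemma 3, $S$ is the action of an element of $E$. This defines $\pi$, and $\pi\iota=\mathrm{id}$. ∎

### 5.2. Compact operators

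Let $\Delta$ be an injective Hilbert–Schmidt operator on $E$, and let $R_x$ denote right multiplication by $x$. Since $\Delta\mu$ is Hilbert–Schmidt, $x\mapsto\Delta R_x$ is a Hilbert–Schmidt map from $E$ into the space of Hilbert–Schmidt operators on $E$. It is injective because $\Delta R_x1=\Delta x$.

Its modulus $K$ is thus a positive, injective, compact operator on $E$ with $\|Kx\|=\|\Delta R_x\|_{HS}$. Scale $\Delta$ so that $\|K\|\le1$. From $R_{ax}=R_xR_a$ we get
$$\|K(ax)\|\le3\|a\|\,\|Kx\|.$$

The Heinz inequality [Kat] states that if $\|S\|\le M$ and $\|KSx\|\le M\|Kx\|$ for all $x$, then $\|K^\theta Sx\|\le M\|K^\theta x\|$ for $0\le\theta\le1$. Therefore
$$\|K^\theta(ax)\|\le3\|a\|\,\|K^\theta x\|.\tag{5.3}$$

Put $\theta_n=n/(n+1)$. For $j\ge1$, let $\omega_{nj}=2^{-j(n+1)}$ if $j\ne n$, and let $\omega_{nn}=n^2$. With constants $\beta_n>0$ to be chosen, define
$$|h|_n^2=\beta_n^2\sum_{j\ge1}\omega_{nj}\|K^{\theta_n}D_jh\|^2.$$
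Both coordinate maps belong to $\mathcal D$. So these are norms, and $|\cdot|_0$ is equivalent to $\|\cdot\|$. Condition (ii) of Lemma 4 follows from (5.3). If $D_n=D$ and $Dh=0$, then
$$|h|_n\le\beta_n\|h\|,\qquad |h'|_n\ge\beta_nn\|KDh'\|.$$
This gives (iii).

The formula for $|\cdot|_n$ embeds $H_n$ isometrically in $\bigoplus_jE$. Under these embeddings, the map $H_n\to H_{n+1}$ is a restriction of
$$\frac{\beta_{n+1}}{\beta_n}\bigoplus_j\Big(\frac{\omega_{n+1,j}}{\omega_{nj}}\Big)^{1/2}K^{\theta_{n+1}-\theta_n}.$$
This operator is compact, since its blocks are compact and their norms tend to zero. Choose the $\beta_n$ recursively so that its norm is at most $2^{-n}$. Then (i) holds, and the operator $T$ of Lemma 4 is compact. ∎

### 5.3. Subnormal left invertible operators

Let $r_j=j/(j+1)$ and $c_1=1$. Given $c_1,\dots,c_j$, choose an integer $n_j\ge1$ and then $c_{j+1}>0$ so that
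$$\sum_{i<j}c_i(i+1)^2r_i^{n_j}\le c_jr_j^{n_j},\qquad c_{j+1}(j+2)^2\le2^{-j-1}\min_{i\le j}c_ir_i^{n_i}.$$
The first choice is possible because $r_i<r_j$ for $i<j$. Define
$$|h|_n^2=\sum_{j\ge1}c_jr_j^n\,\nu_j(h)^2.$$
Since $\sum_j c_j(j+1)^2<\infty$, conditions (i) and (ii) of Lemma 4 hold. By (4.1) and our choices,
$$c_jr_j^{n_j}\nu_j(h)^2\le|h|_{n_j}^2\le3c_jr_j^{n_j}\nu_j(h)^2.$$
This gives (iii).

The operator $T$ of Lemma 4 is bounded below, since $|h|_{n+1}^2\ge\frac12|h|_n^2$. It is analytic, since $\bigcap_n\mathcal H_n=0$. Finally,
$$(h_n)_n\mapsto\big((c_jr_j^n)^{1/2}h_n\big)_{j,n}$$
is an isometry from $\mathcal H$ into $\bigoplus_j\ell^2(\mathbb Z;(H,\nu_j))$. It intertwines $T$ with the normal operator $\bigoplus_j\sqrt{r_j}\,U_j$, where $U_j$ is the bilateral shift. So $T$ is subnormal. ∎

## 6. Proof of Corollary C

For (1), it suffices by Theorems A and B to find a separable unital Banach algebra $A$ such that, for $1\le i<j$, the equality $i[1]=j[1]$ holds in $V(A)$ exactly when $i\ge m$ and $k\mid j-i$.

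In the Cuntz algebra $\mathcal O_{k+1}$ we have $[1]=(k+1)[1]$, and $[1]$ generates $K_0(\mathcal O_{k+1})\cong\mathbb Z/k$ [Cu]. So there $i[1]=j[1]$ exactly when $k\mid j-i$. This settles the case $m=1$.

For $m\ge2$ we take $A=\mathcal O_{k+1}\times B$, where $B$ is constructed so that $i[1]=j[1]$ in $V(B)$ exactly when $i\ge m$.

Let $Z=\prod_{n\ge1}\mathbb{CP}^{m-1}$, and let $L_n$ be the pullback of the hyperplane bundle from the $n$th factor. Let $Q$ be the Hilbert $C(Z)$-module $\bigoplus_n\Gamma(L_n)$. Kasparov's stabilization theorem [Kas] states that $P\oplus\ell^2(C(Z))\cong\ell^2(C(Z))$ for every countably generated Hilbert module $P$. Each $L_n^{\oplus m}$ has a nowhere vanishing section, given by the homogeneous coordinates. So for $i\ge m$ the module $Q^i$ has $\ell^2(C(Z))$ as a summand, and hence $Q^i\cong\ell^2(C(Z))$.

Let $B$ be the unital C\*-algebra of adjointable operators on $Q$ generated by the entries of a unitary $Q^m\to Q^{m+1}$. It is separable, and $i[1]=j[1]$ in $V(B)$ whenever $m\le i<j$.

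Conversely, suppose $i[1]=j[1]$ with $i<j$. Iterating gives $Q^i\cong Q^l$ for arbitrarily large $l$, so $Q^i\cong\ell^2(C(Z))$. Thus $Q^i$ has a nowhere vanishing element. By compactness of $Z$, some finite truncation of it vanishes nowhere. Fixing the remaining coordinates gives a nowhere vanishing section of $\bigoplus_{n\le N}L_n^{\oplus i}$ over $(\mathbb{CP}^{m-1})^N$. The Euler class $\prod_{n\le N}c_1(L_n)^i$ must then be zero, which forces $i\ge m$.

For (2), every countable abelian group is $K_0$ of a separable unital C\*-algebra [R2, §4.3]. Apply Theorem A and Lemma 1. ∎

## 7. Cowen–Douglas operators

This section is independent of §§3–6. We restrict functions of several variables to a wildly oscillating analytic disc. The restriction loses no information, so a space of functions of one variable retains the topology of $X$.

### 7.1. The ambient space

Embed $X$ in $\mathbb R^d\subset\mathbb C^d$. Let $U'\subset U\subset W$ be the open neighbourhoods of $X$ in $\mathbb C^d$ of radii $\epsilon,2\epsilon,3\epsilon$. They are connected. For small $\epsilon$, the set $W$ deformation retracts onto $X$. It is also Stein, because
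$$\operatorname{dist}(x+iy,X)^2=\operatorname{dist}(x,X)^2+|y|^2$$
is strictly plurisubharmonic near $X$.

On a Stein manifold, the holomorphic and topological classifications of vector bundles agree [Gr], and every holomorphic vector bundle is a summand of a trivial one [Fo]. Hence restriction gives an isomorphism
$$V(\mathcal O(W))\cong V(C(X)),\tag{7.1}$$
and the right side is the monoid of vector bundles over $X$.

Let $A^2(U)$ be the Bergman space, and let $\|\cdot\|_U$ and $\|\cdot\|_{U'}$ denote $L^2$ norms for volume measure. Let $\mathcal K$ be the Hilbert space of series $F=\sum_{n\in\mathbb Z}F_n(w)z^n$, with $F_n\in A^2(U)$, under one of the following norms:
$$\text{(s)}\quad\|F\|^2=\sum_n(4^n+4^{-n})\|F_n\|_U^2,$$
$$\text{(e)}\quad\|F\|^2=\sum_n\big(\|F_n\|_U^2+n^2\|F_n\|_{U'}^2\big).$$
Put $\Omega=\frac12\mathbb D$ in case (s), and $\Omega=\mathbb D$ in case (e).

In both cases $\sum_n\|F_n\|_{U'}\le C\|F\|$. So $F$ defines a continuous function on $\mathbb T\times U'$, holomorphic in $w$, and this function determines $F$. Convergence in $\mathcal K$ implies locally uniform convergence on $\mathbb T\times U'$.

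Multiplication by any element of $\mathcal O(W)$ is bounded on $\mathcal K$. In case (s), $\|M_z^{\pm1}\|\le2$. In case (e), $\|M_z^k\|\le1+|k|$ for all $k\in\mathbb Z$. In both cases, therefore, $M_z-\lambda$ is invertible on $\mathcal K$ for $\lambda\in\Omega$.

### 7.2. A disc of uniqueness

Choose a dense sequence $(\zeta_k,v_k)$ in $\mathbb T\times\mathbb D^d$, and put $z_k=(1-2^{-k})\zeta_k$. A sequence whose distances to $\mathbb T$ decrease geometrically is interpolating for $H^\infty$ [Ho, Ch. 10]. So there is a bounded holomorphic map $g:\mathbb D\to\mathbb C^d$ with $g(z_k)=v_k$.

Fix $w^0\in U'$. Put $f=w^0+\delta g$, with $\delta>0$ so small that $f(\mathbb D)$ lies in a compact subset $L$ of $U'$. We also write $f$ for its boundary function.

**Lemma 5.** *Let $G$ be continuous on $\mathbb T\times U'$ and holomorphic in the second variable. If $G(z,f(z))=0$ for almost every $z\in\mathbb T$, then $G=0$.*

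*Proof.* Fix $\zeta\in\mathbb T$. The function $h(z)=G(\zeta,f(z))$ belongs to $H^\infty$. Its boundary values equal $G(\zeta,f(z))-G(z,f(z))$ almost everywhere. By uniform continuity of $G$ on $\mathbb T\times L$, their essential supremum over arcs shrinking to $\zeta$ tends to zero. The Poisson formula then gives $h(z)\to0$ as $z\to\zeta$ in $\mathbb D$.

Given $v\in\mathbb D^d$, choose a subsequence with $(\zeta_k,v_k)\to(\zeta,v)$. Along it,
$$G(\zeta,w^0+\delta v)=\lim h(z_k)=0.$$
So $G(\zeta,\cdot)$ vanishes on an open set, and hence on all of $U'$. ∎

### 7.3. The operator and its commutant

The formula $\rho F(z)=F(z,f(z))$ defines a bounded map $\rho:\mathcal K\to L^\infty(\mathbb T)$. It is injective by Lemma 5. Set
$$\mathcal H=\{F\in\mathcal K:\rho F\in H^\infty\},\qquad T=M_z|_{\mathcal H}.$$
The subspace $\mathcal H$ is closed, contains $1$, and is invariant under $M_z$ and $\mathcal O(W)$. For $\lambda\in\Omega$, define the bounded functional $\varepsilon_\lambda(F)=(\rho F)(\lambda)$ on $\mathcal H$.

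For $\lambda\in\Omega$, the operator $T-\lambda$ is bounded below, and
$$\operatorname{ran}(T-\lambda)=\ker\varepsilon_\lambda.\tag{7.2}$$
The inclusion $\subset$ is clear. Conversely, if $\varepsilon_\lambda(F)=0$, then $G=(M_z-\lambda)^{-1}F$ satisfies $\rho G=\rho F/(z-\lambda)\in H^\infty$, so $G\in\mathcal H$.

We have $\varepsilon_\lambda(1)=1$, and the functionals $\varepsilon_\lambda$ separate the points of $\mathcal H$. Hence $T^*\in B_1(\Omega)$. If $F\in\bigcap_nT^n\mathcal H$, then $\rho F$ vanishes to infinite order at $0$, so $F=0$. Thus $T$ is analytic.

Let $Y\in\{T\}'$ and $F\in\mathcal H$. The vector $F-\varepsilon_\lambda(F)1$ belongs to the $Y$-invariant subspace (7.2). Therefore
$$\varepsilon_\lambda(YF)=\varepsilon_\lambda(Y1)\,\varepsilon_\lambda(F)\qquad(\lambda\in\Omega).$$
It follows that $\rho(YF)=\rho(Y1)\rho(F)$. By Lemma 5,
$$YF=(Y1)\,F\quad\text{on }\mathbb T\times U'.\tag{7.3}$$
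So $\pi(Y)=(Y1)(1,\cdot)|_X$ defines a unital homomorphism. We obtain
$$\mathcal O(W)\longrightarrow\{T\}'\xrightarrow{\ \pi\ }C(X),\tag{7.4}$$
where the first map is multiplication and the composite is restriction.

### 7.4. Proof of Theorem D

Using (7.1), represent $\xi$ by an idempotent $p\in M_N(\mathcal O(W))$, taking $p=1$ for the trivial line bundle. Put
$$T_\xi=T^{(N)}|_{p\mathcal H^N}.$$
This operator is analytic, and $T_\xi-\lambda$ is bounded below for $\lambda\in\Omega$. Applied coordinatewise, $\varepsilon_\lambda$ maps $p\mathcal H^N$ onto the $r$-dimensional space $\operatorname{ran}p(f(\lambda))$. By (7.2), its kernel there is $\operatorname{ran}(T_\xi-\lambda)$. These kernels have zero intersection, so $T_\xi^*\in B_r(\Omega)$.

By (7.1), (7.4) and Lemma 1, the map $[\xi]\mapsto[T_\xi]$ is a well-defined monoid homomorphism $V(C(X))\to\mathcal V(T)$ with a left inverse. This proves (1), (4), and the first equivalence in (2).

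For the rest of (2), represent $\eta$ by $q\in M_{N'}(\mathcal O(W))$. Let $Y=qYp$ be an intertwiner from $T_\xi$ to $T_\eta$ with dense range. For $x\in X$, evaluation at $(1,x)$ maps $q\mathcal H^{N'}$ continuously onto the finite-dimensional fibre $\eta_x$. It therefore maps $\operatorname{ran}Y$ onto $\eta_x$. By (7.3), the bundle map $\pi(Y):\xi\to\eta$ is onto in every fibre. If $T_\xi$ and $T_\eta$ are quasisimilar, there are such maps in both directions. The ranks then agree, and $\xi\cong\eta$.

For (3), let $e=pep$ be an idempotent matrix over $\{T\}'$. By (7.3), it is multiplication by a continuous idempotent matrix function on the connected set $\mathbb T\times U'$. This function has constant rank, so $\pi(e)=0$ implies $e=0$. The same applies to $p-e$. Thus a nontrivial idempotent in $\{T_\xi\}'$ splits $\xi$ nontrivially. The converse follows from (1).

In case (s), $\mathcal K$ embeds isometrically in $L^2(\frac12\mathbb T\cup2\mathbb T;A^2(U))$, where multiplication by $z$ is normal. So $T_\xi$ is subnormal. Replacing every $T_\xi$ by $2T_\xi$ changes $\Omega$ to $\mathbb D$.

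In case (e), the bound on $\|M_z^k\|$ shows that $T_\xi$ has spectral radius at most $1$. Hence $\sigma(T_\xi)=\overline{\mathbb D}$. Moreover,
$$\|zF\|^2-\|F\|^2=\sum_n(2n+1)\|F_n\|_{U'}^2 .$$
Restriction $A^2(U)\to A^2(U')$ is compact. So $M_z^*M_z-1$ is block diagonal, with compact blocks of norm at most $|2n+1|/(1+n^2)$, and is therefore compact. Compressing to $p\mathcal H^N$ shows that $T_\xi^*T_\xi-1$ is compact. Since $T_\xi$ is Fredholm, it is essentially unitary. ∎

### 7.5. Proof of Corollary E

Taking adjoints preserves direct sums, similarity, quasisimilarity and strong irreducibility. It also gives $\mathcal V(T^*)\cong\mathcal V(T)$.

For (1), take $X=\mathbb{RP}^2$. Complex bundles over $X$ are classified by rank and by $c_1\in H^2(X;\mathbb Z)=\mathbb Z/2$. The nontrivial line bundle $\eta$ therefore satisfies $\eta\oplus\eta\cong\mathbf 1\oplus\mathbf 1$, and $[\eta]-[\mathbf 1]$ has order two in $K^0(X)$. Put $R_1=T_{\mathbf 1}^*$ and $R_2=T_\eta^*$, and note that $K_0(\{R_1\oplus R_1\}')\cong K_0(\{R_1\}')$.

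For (2), take $X=S^5$. Bundles of rank $r$ are classified by $\pi_4(U(r))$, which is $0,\ \mathbb Z/2,\ 0$ for $r=1,2,3$. The nontrivial rank-two bundle $\xi$ is therefore indecomposable, and $\mathbf 1\oplus\xi$ is trivial. Put $R=T_{\mathbf 1}^*$ and $R'=T_\xi^*$. ∎

**A direct check.** Since Corollary E contradicts published statements, here is a counterexample to (J1) and (J3) that avoids the Oka principle.

Run §§7.1–7.3 with $X=S^2\subset\mathbb C^3$, taking $\epsilon$ so small that $w_1^2+w_2^2+w_3^2\ne0$ on $W$. Let $\mathcal H_+$ and $\mathcal H_-$ consist of the elements of $\mathcal H$ that are even and odd in $w$, respectively. Put $T_\pm=T|_{\mathcal H_\pm}$. Division by $z-\lambda$ preserves parity, and $\varepsilon_\lambda$ is nonzero on both spaces because $f(\lambda)\neq0$. So $T_\pm^*\in B_1(\Omega)$.

The matrix
$$\begin{pmatrix}w_3&w_1-iw_2\\w_1+iw_2&-w_3\end{pmatrix}$$
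is odd, and its square is $(w_1^2+w_2^2+w_3^2)I$. Multiplication by it gives $T_+\oplus T_+\sim T_-\oplus T_-$.

By the proof of (7.3), any intertwiner $Y:\mathcal H_+\to\mathcal H_-$ is multiplication by the odd function $Y1$. By the Borsuk–Ulam theorem, $(Y1)(1,x)=0$ for some $x\in S^2$. Every function in $\overline{\operatorname{ran}Y}$ vanishes at $(1,x)$, but some coordinate function $w_j\in\mathcal H_-$ does not. Hence $T_+$ and $T_-$ are not quasisimilar.
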